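\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[bbgreekl]{mathbbol}
\usepackage{amsfonts}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Prism}{{\mathbbl{\Delta}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
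\newcommand{\fib}{\mathrm{fib}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ctimes}{\mathbin{\widehat{\otimes}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\begin{document}

\title{Crystals, regulators and Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral Chern classes of perfect complexes that underlie crystals. In characteristic $p$, we attach secondary classes to a crystal and show that, on a smooth proper variety, they are torsion in weights $\geq 2$. This is a crystalline analogue of Reznikov's theorem. It implies that the syntomic Chern classes of these weights vanish when the odd crystalline cohomology is torsionfree, answering a question of Bhatt for such varieties. In relative prismatic cohomology, we determine the exact ideal annihilating the Chern classes of crystals over every bounded prism. In particular, Bhatt's bound by Bernoulli denominators holds integrally, with no hypothesis.
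\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a vector bundle with flat connection on a smooth projective variety $X/\mathbf{C}$. Its Chern classes in $H^{2i}(X,\Z)$ are torsion, and the connection lifts them to secondary classes in $H^{2i-1}(X,\mathbf{C}/\Z)$. By a theorem of Reznikov \cite{Rez}, the secondary classes are also torsion when $i \geq 2$. Bhatt \cite{Bh} proved crystalline and prismatic analogues of the first statement. In this paper we prove a crystalline analogue of the second, and we use the same construction to put the prismatic result in its optimal form.

Throughout, $p$ is a fixed prime.

\subsection{Positive characteristic}

Let $X$ be a smooth variety over a perfect field $k$ of characteristic $p$. Let $M \in \Perf(X)$ be the value on $X$ of a crystal of perfect complexes on $(X/W(k))_\crys$; for example, $M$ could be a coherent sheaf that lifts to a $p$-torsionfree coherent crystal. The crystalline Chern classes of $M$ vanish, by Esnault--Shiho \cite{ESChern} for locally free crystals and by Bhatt \cite[Theorems 1.1 and 5.6]{Bh} in general. These classes have refinements $c_i^\Syn(M)$ in syntomic cohomology, which sits in an exact sequence
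\[ H^{2i-1}_\crys(X) \xrightarrow{\partial} H^{2i}_\Syn(X,\Z_p(i)) \to H^{2i}\big(\mathrm{Fil}^i_{\mathcal N} R\Gamma_\crys(X)\big) \xrightarrow{\varphi_i-1} H^{2i}_\crys(X). \]
Bhatt asked whether the refinements vanish when $X$ is proper and $k=\overline{k}$ \cite[Question 1.2]{Bh}. The answer is known to be positive for $i=1$ (Petrov--Vologodsky), for convergent crystals, and after inverting $p$; see \cite[Remark 5.11]{Bh}. Our first result applies to all crystals and all perfect fields.

\begin{theorem}[Secondary classes of crystals are torsion, Theorem~\ref{SynVanish}]
\label{MainCrys}
Let $X$ be a smooth proper variety over a perfect field $k$, and let $E$ be a crystal of perfect complexes with value $M \in \Perf(X)$. For each $i \geq 2$, there is a natural \emph{torsion} class $\widehat{c}_i(E) \in H^{2i-1}_\crys(X)$ with $\partial \widehat{c}_i(E) = c_i^\Syn(M)$. In particular, if $H^{2i-1}_\crys(X)$ is torsionfree, then
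\[ c_i^\Syn(M) = 0 \quad \text{in} \quad H^{2i}_\Syn(X,\Z_p(i)). \]
\end{theorem}

The hypothesis in the last assertion does not force $\partial$ to vanish. For a supersingular abelian threefold over $\overline{k}$ and $i=2$, for instance, the image of $\partial$ is an infinite torsion group. The content of the theorem is that the class is torsion \emph{before} $\partial$ is applied. As in Reznikov's theorem, weight $1$ must be excluded: the vanishing fails for elliptic curves over finite fields \cite[Example 5.15]{Bh}.

\begin{remark}
Together with the known case $i=1$, Theorem~\ref{MainCrys} answers Bhatt's question for every $X$ whose odd crystalline cohomology is torsionfree. This covers almost all reductions of any given smooth proper complex variety, since we may spread it out over a smooth $\Z$-algebra over which its de Rham cohomology is free. We do not settle the question for arbitrary $X$. What remains open is whether $\partial$ kills the torsion class $\widehat{c}_i(E)$.
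\end{remark}

To prove Theorem~\ref{MainCrys}, we show that $\widehat{c}_i$ is constant modulo torsion in smooth connected families, and that crystals of a given rank lie, up to isogeny, in finitely many such families. The finitely many values are permuted by Frobenius and by Galois, and they then vanish for weight reasons.

\subsection{Mixed characteristic}

For $i \geq 1$, let $w_i$ be the largest power of $p$ dividing $\gamma^i-1$ for all $\gamma \in \Z_p^*$. This is the Bernoulli denominator written $w(\Z_p,i)$ in \cite{Bh}. For odd $p$, it is $p^{v_p(i)+1}$ if $(p-1) \mid i$, and $1$ otherwise. For $p=2$, it is $2^{v_2(i)+2}$ if $i$ is even, and $2$ otherwise.

Let $(A,I)$ be a bounded prism. Bhatt proved that $w_i$ kills the $i$-th Chern class of a crystal in $H^{2i}_\Prism(X/A;\Z/p^n)\{i\}$ for every $n$ \cite[Theorems 1.4 and 7.7]{Bh}. He obtained the integral statement when the cohomology has bounded $p^\infty$-torsion, and he expected it to hold in general. We prove this, and we find the best possible bound over each prism. It is given by the annihilator $\fa_i(A) \subset A$ of a canonical element $\tau_i \in A\{i\}/w_i$ (Definition~\ref{deftau}). When $p$ is odd and $(p-1) \mid i$, this ideal is
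\[ \fa_i(A) = \{ a \in A \mid a I^{i/(p-1)} \subset w_i A \}. \]

\begin{theorem}[The annihilator of prismatic Chern classes, Theorems~\ref{PrismVanish} and \ref{Optimal}]
\label{MainPrism}
Let $(A,I)$ be a bounded prism and let $i > 0$.
\begin{enumerate}
\item Let $X$ be any $p$-adic formal $A/I$-scheme. If $M \in \Perf(X)$ lifts to a prismatic crystal, or to a $\varphi$-twisted prismatic crystal, then
\[ \fa_i(A) \cdot c_i(M) = 0 \quad \text{in} \quad H^{2i}_\Prism(X/A)\{i\}. \]
In particular, $w_i c_i(M) = 0$.
\item There are a smooth projective $X$ and a vector bundle $M$, admitting lifts of both kinds, such that the annihilator of $c_i(M)$ is exactly $\fa_i(A)$.
\end{enumerate}
\end{theorem}

We prove (1) more generally for Hodge--Tate crystals. The ideal $\fa_i(A)$ equals $w_iA$ if $A/I$ is $p$-torsionfree, and it is the unit ideal if $I=(p)$. Thus the crystalline and prismatic theorems of \cite{Bh} are both consequences of Theorem~\ref{MainPrism}. On the other hand, the syntomic version for $F$-gauges proposed in \cite[Question 7.16]{Bh} is false as stated (Example~\ref{Tate}).

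Both theorems come from one construction. A perfect complex over a $\delta$-ring $B$ has Chern classes in the cohomology of $\Spf(B) \times \Sigma$, where $\Sigma$ is the prismatization of $\Z_p$. The homology of $\Sigma$ in weight $i$ lives in two degrees. One group is cyclic of order $w_i$ and controls the Chern classes over every prism; the other produces the secondary classes.

\begin{remark}[Related work]
The map $\Spf(B) \times \Sigma \to \Spf(B)^\Prism$ underlying our construction is due to Bhatt--Lurie \cite{BL}, and the passage from vector bundles to perfect complexes is taken from \cite{Bh}. The element $\tau_{p-1}$ is the class $v_1$ of \cite{BM,BhF}. Secondary classes of \'etale local systems have been studied by Pappas \cite{Pa}, and in work of Pan--Petrov announced in \cite[\S 6.6]{ALRS}. The use of rigidity goes back to the complex case \cite{Rez}. The idea of playing Frobenius against boundedness appears in \cite{ESConv,EG}; see also \cite{Mod} for moduli of isocrystals.
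\end{remark}

\begin{notation}
Write $\widehat{D}(\Z_p)$ for the $\infty$-category of derived $p$-complete complexes, indexed cohomologically. The symbol $\ctimes$ denotes the derived tensor product, over $\Z_p$ unless otherwise indicated, completed at $p$, or at $(p,I)$ when a prism is involved. We often use that a complex of $\Z_p$-modules is the direct sum of its shifted cohomology groups.
\end{notation}

\section{Cohomology of Breuil--Kisin twists}

This section contains the calculation on which both main theorems rest (Proposition~\ref{Corep}). We use the following facts from \cite{APC}.

\begin{notation}[The stack $\Sigma$]
\label{Sigma}
Let $\Sigma$ be the Cartier--Witt stack, with Hodge--Tate ideal $\cI$ and Breuil--Kisin twists $\cO\{i\}$.
\begin{enumerate}
\item A quasi-coherent complex $\cF$ on $\Sigma$ is a crystal $A \mapsto \cF(A)$ of $(p,I)$-complete complexes on the category of bounded prisms, and $R\Gamma(\Sigma,\cF) = \lim_A \cF(A)$ \cite[\S 3.3]{APC}.
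\item The complex $R\Gamma(\Sigma,\cF/\cI)$ is the fibre of the Sen operator, which acts on the pullback of $\cF$ to a fixed $\Z_p$-point of the Hodge--Tate divisor \cite[\S 3.5]{APC}.
\item The prism $A_q = (\Z_p[[q-1]],([p]_q))$ gives a flat cover of $\Sigma$. The group $\Gamma = \Z_p^*$ acts on $A_q$ by $q \mapsto q^\gamma$. The element $t = \log_\Prism(q^p) \in A_q\{1\}$ satisfies $\gamma(t) = \gamma t$ and $\varphi(t)=t$, and $t/(q-1)$ generates $A_q\{1\}$ \cite[\S\S 2.6 and 3.2]{APC}.
\end{enumerate}
\end{notation}

\begin{lemma}
\label{Sections}
Let $i \geq 1$, $a \geq 0$ and $p^n \geq w_i$. Restriction to $A_q$ identifies $H^0(\Sigma,\cI^{-a}\{i\}/p^n)$ with the cyclic group of order $w_i$ generated by $(p^n/w_i)t^i$.
\end{lemma}

\begin{proof}
Put $L_n = (\Z/p^n)((q-1))$. Both $q-1$ and $[p]_q$ are units in $L_n$, so flat descent embeds our group in $(L_n t^i)^\Gamma$. The group $\Gamma$ acts faithfully on the local field $L_1$, and $L_1$ is finite over the closed subfield generated by any nonconstant element. Hence an open subgroup of $\Gamma$ fixes only the constants in $L_1$. By induction on $n$, the same is true in $L_n$. Applying this to $1+p^n\Z_p$ gives $(L_nt^i)^\Gamma = (\Z/p^n \cdot t^i)^\Gamma$, which is generated by $(p^n/w_i)t^i$.

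Conversely, Bhatt--Mathew \cite[Theorem 1.8]{BM} show that, for a regular $p$-torsionfree ring, the map from syntomic cohomology of weight $i$ to the \'etale cohomology of the generic fibre is an isomorphism in degrees $<i$. Thus $H^0_\Syn(\Z_p,\Z/p^n(i)) = H^0(\Q_p,\Z/p^n(i))$ has order $w_i$. This group injects into $H^0(\Sigma,\cI^{-a}\{i\}/p^n)$, as one sees over $\cO_{\mathbf{C}_p}$, whose syntomic complex is $\Z_p t^i \subset A_{\mathrm{inf}}\{i\}$.
\end{proof}

\begin{definition}
\label{deftau}
Let $\tau_i \in H^0(\Sigma,\cO\{i\}/w_i)$ be the section that restricts to $t^i$ on $A_q$. For a bounded prism $(A,I)$, let $\fa_i(A)$ be the annihilator of its value $\tau_i(A) \in A\{i\}/w_iA\{i\}$.
\end{definition}

\begin{lemma}
\label{Ideal}
Let $(A,I)$ be a bounded prism.
\begin{enumerate}
\item If $I=(p)$, then $\tau_i(A)=0$, so $\fa_i(A)=A$.
\item If $A/I$ is $p$-torsionfree, then $\fa_i(A) = w_iA$.
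\item If $p$ is odd and $i=(p-1)m$, then $\fa_i(A) = \{a \in A \mid aI^m \subset w_iA\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), there is a map of prisms $A_q \to A$ sending $q$ to $1$, and it kills $t$. For the rest we may assume that $i=(p-1)m$, since otherwise $w_i=1$. We have $(q-1)^{p-1} \equiv [p]_q$ modulo $p$, and therefore $(q-1)^i \equiv [p]_q^m$ modulo $p^{v_p(m)+1}$. By flat descent, $\tau_i$ generates the subsheaf $\cI^m\{i\} \subset \cO\{i\}$ modulo $p^{v_p(m)+1}$. This modulus is $w_i$ when $p$ is odd, which gives (3). In (2), the ring $A$ is $p$-torsionfree and $I$ generates an invertible ideal of $A/p$. So $\tau_i(A)$ is a nonzerodivisor modulo $p$, and hence modulo $w_i$.
\end{proof}

We now allow coefficients. Because of the $I$-adic completion, $R\Gamma(\Sigma,-)$ need not satisfy a K\"unneth formula. It does satisfy a universal coefficient theorem.

\begin{proposition}[The homology of $\Sigma$]
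\label{Corep}
For each perfect complex $\cF$ on $\Sigma$, there are $Q(\cF) \in \widehat{D}(\Z_p)$ and an isomorphism
\[ R\Gamma(\Sigma, C \ctimes \cF) \simeq \RHom(Q(\cF),C), \]
natural in $C \in \widehat{D}(\Z_p)$. In particular, the left side commutes with limits in $C$. If $\cF = \cI^{-a}\{i\}$ with $a \geq 0$ and $i \geq 1$, then $Q(\cF)$ lies in degrees $\leq 0$, and the map $Q(\cF) \to \Z/w_i$ corresponding to $\tau_i$ is an isomorphism on $H^0$.
\end{proposition}

\begin{proof}
By Notation~\ref{Sigma} (2) and d\'evissage, $P_m = R\Gamma(\Sigma,\cF/\cI^m)$ is a perfect $\Z_p$-complex, and $R\Gamma(\Sigma, C \ctimes \cF/\cI^m) = C \otimes P_m$. Passing to the limit over $m$, we may take $Q(\cF)$ to be the $p$-completion of $\mathrm{colim}_m P_m^\vee$.

If $\cF = \cI^{-a}\{i\}$, then $P_m$ has Tor amplitude in $[0,1]$, so $Q(\cF)$ lies in degrees $\leq 0$. For $N = H^0(Q(\cF))$, we then have $\Hom(N,\Z/p^n) = H^0(\Sigma,\cF/p^n)$. By Lemma~\ref{Sections}, the map $\tau_i: N/p^nN \to \Z/w_i$ is an isomorphism for all large $n$. As $N$ is derived $p$-complete, Nakayama's lemma shows that it is a cyclic $\Z_p$-module. Hence $N = \Z/w_i$.
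\end{proof}

From now on, write $Q_i = Q(\cO\{i\})$.

\begin{corollary}
\label{Evaluate}
Let $i \geq 1$.
\begin{enumerate}
\item For every bounded prism $(A,I)$ and every $C \in \widehat{D}(\Z_p)$, the ideal $\fa_i(A)$ kills the image of the evaluation map $H^*(\Sigma, C \ctimes \cO\{i\}) \to H^*(C \ctimes A\{i\})$.
\item For $a \geq 0$, evaluation at the prism $(\Z_p,(p))$,
\[ R\Gamma(\Sigma, C \ctimes \cI^{-a}\{i\}) \to C \otimes p^{-a}\Z_p\{i\}, \]
is null-homotopic as a natural transformation in $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\cF = \cI^{-a}\{i\}$. By the Yoneda lemma, evaluation at $A$ is classified by an element $\epsilon \in H^0(Q(\cF) \ctimes \cF(A))$: it sends $\beta: Q(\cF) \to C[n]$ to $(\beta \otimes 1)(\epsilon)$. The fibre of $Q(\cF) \to \Z/w_i$ lies in degrees $\leq -1$, and completed tensor products preserve this condition. Thus
\[ H^0(Q(\cF) \ctimes \cF(A)) = \cF(A)/w_i\cF(A). \]
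By naturality for the map $Q(\cF) \to \Z/w_i$, this identification takes $\epsilon$ to the image of $\tau_i(A)$. Now (1) holds because $\beta \otimes 1$ is $A$-linear, and (2) follows from Lemma~\ref{Ideal} (1).
\end{proof}

\section{Chern classes over $\delta$-rings}

In this section we construct the regulators and record their formal properties. We first recall the form in which we use Chern classes.

\begin{notation}[Chern classes on prisms]
\label{ChernPrism}
For a bounded prism $(B,J)$, set
\[ \Psi_i(B) = \fib\big(\varphi-1: B\{i\} \to J^{-i}B\{i\}\big). \]
Forgetting the Nygaard filtration gives a natural map $R\Gamma_\Syn(\Spf(B/J),\Z_p(i)) \to \Psi_i(B)$. The syntomic Chern classes of \cite[\S 9]{APC} extend to the connective $K$-theory space by \cite[Remark 4.11]{Bh}, so we obtain natural maps
\[ K(B/J) \to \Omega^\infty(\Psi_i(B)[2i]) \to \Omega^\infty(B\{i\}[2i]). \]
The composite gives the prismatic Chern classes of \cite[Construction 7.6]{Bh}. The extension to $K$-theory uses that $\Z \times B\GL_\infty \to K$ is Zariski locally a homology equivalence \cite[Corollary 4.9]{Bh}. The same fact for $K \times K$ extends the Whitney formula from vector bundles to $K$-theory.
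\end{notation}

\begin{construction}[Regulators]
\label{Regulator}
A \emph{$\delta$-diagram} is a diagram $\{B_\alpha\}$ of $p$-complete and $p$-torsionfree $\delta$-rings. Given one, put $C = \lim_\alpha B_\alpha \in \widehat{D}(\Z_p)$. Let $E$ be a perfect complex on the diagram, that is, an object of $\lim_\alpha \Perf(B_\alpha)$. More generally, $E$ may be a point of $\lim_\alpha K(B_\alpha)$.

For each bounded prism $(A,I)$, the $\delta$-ring $B_\alpha \ctimes A$ is $(p,I)$-completely flat over $A$, so it is a bounded prism \cite[Lemma 3.7]{BS}. Pull $E$ back along $B_\alpha \to (B_\alpha \ctimes A)/I$, apply the maps of Notation~\ref{ChernPrism}, and take the limit over $A$ and $\alpha$. By Proposition~\ref{Corep}, we obtain a class
\[ \beta_i(E) \in H^{2i}(\Sigma, C \ctimes \cO\{i\}) = \Hom(Q_i,C[2i]). \]
For $\lambda \in H^{-1}(Q_i)$, define the \emph{regulator}
\[ r_\lambda(E) = \beta_i(E)(\lambda) \in H^{2i-1}(C). \]
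These classes are natural in the $\delta$-diagram.
\end{construction}

\begin{lemma}
\label{Formal}
We have $r_\lambda(\varphi^*E) = \varphi(r_\lambda(E))$. Modulo torsion, $r_\lambda$ is additive in exact triangles.
\end{lemma}

\begin{proof}
The first claim holds because $\varphi$ is a map of $\delta$-rings. For an exact triangle $E' \to E \to E''$, the Whitney formula writes $\beta_i(E)-\beta_i(E')-\beta_i(E'')$ as the sum of the products $\beta_j(E')\beta_l(E'')$ with $j+l=i$ and $j,l \geq 1$. Such a product factors through the map $Q_i \to Q_j \ctimes Q_l$ that classifies the product of the two universal classes. The complex $\tau^{\leq -1}Q_j \ctimes \tau^{\leq -1}Q_l$ lies in degrees $\leq -2$, so $H^{-1}(Q_j \ctimes Q_l)$ is killed by $w_jw_l$ by Proposition~\ref{Corep}.
\end{proof}

Our main example is the following.

\begin{notation}[Crystals]
\label{Crystals}
Let $k$ be a perfect field, let $W=W(k)$, and let $X/k$ be a smooth variety. Every prism in the absolute prismatic site of $X$ is $p$-torsionfree, so this site is a $\delta$-diagram. Its limit is $R\Gamma_\crys(X)$, and its perfect complexes are the crystals of perfect complexes. Hence such a crystal $E$ has regulators $r_\lambda(E) \in H^{2i-1}_\crys(X)$, natural for all morphisms of schemes between smooth varieties over perfect fields. We may compute them on the cosimplicial $\delta$-diagram $B^\bullet$ obtained as the \v{C}ech nerve of a $\delta$-lift of a finite affine open cover.

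We use the description of crystals as sheaves on the $W$-flat formal stack $X^\Prism$; see \cite{BL}, \cite[\S 2]{BhF} and \cite[Remarks 5.9 and 5.10]{Bh}. Local smooth lifts of $X$ give a flat cover of $X^\Prism$, so coherent crystals are perfect. Let $\iota: X^\HT \to X^\Prism$ be the locus $p=0$. There are faithfully flat maps
\[ X \xrightarrow{\rho} X^\HT \xrightarrow{\pi} X \]
whose composite is the absolute Frobenius $F_X$; we normalize the $W$-structure so that $\rho$ is $k$-linear. The value of a crystal on $X$ is $E_X = \rho^*\iota^*E$. The functor $\rho^*$ identifies coherent sheaves on $X^\HT$ with coherent sheaves on $X$ carrying a flat connection of nilpotent $p$-curvature, and it identifies their cohomology with de Rham cohomology. The same holds in families. Such a sheaf has a finite filtration whose graded pieces have zero $p$-curvature, and these come from $X$ via $\pi^*$ by Cartier descent. Therefore
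\begin{equation}
\label{Devissage}
\pi^*: K_0(X) \to K_0(\Perf(X^\HT)) \quad \text{is surjective.}
\end{equation}
\end{notation}

\section{Rigidity of regulators}

In this section, fix $i \geq 2$ and $\lambda \in H^{-1}(Q_i)$. We show that $r_\lambda$ is constant modulo torsion in families of crystals (Corollary~\ref{Rigid}). The condition $i \geq 2$ enters through a calculation on the affine line.

Let $\cH$ be the complex on $\Sigma$ given by $\cH(A) = R\Gamma_\Prism((A/I)\langle x \rangle/A)$. It is a completed direct sum of weight pieces $\cH_n$, $n \geq 0$. The grading comes from the automorphism $x \mapsto ux$ over the prism $A\langle u^{\pm 1} \rangle$, where $\delta(u)=0$. Evaluation at the prism $A\langle x \rangle$, where $\delta(x)=0$, respects the grading, and so gives maps $\cH_n \to \cO$.

\begin{lemma}
\label{Weights}
For $n \geq 1$, we have $H^1(\Sigma,\cH_n\{i\})=0$.
\end{lemma}

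\begin{proof}
By the Hodge--Tate comparison, $\cH_n(A)/I$ has cohomology $(A/I)x^n$ in degree $0$ and $(A/I)\{-1\}x^{n-1}dx$ in degree $1$. The map $\cH_n(A)/I \to A/I$ is an isomorphism on $H^0$. Hence there is an exact triangle
\[ \cH_n \to \cO \xrightarrow{s} \cL \]
with $\cL$ a line bundle. The complex $\cH(A_q)$ is the $q$-de Rham complex in a variable $y$, where $x$ corresponds to $y^p$ \cite[Theorem 16.22]{BS}. So $\cH_n(A_q)$ is the fibre of multiplication by $[pn]_q$ on $A_q$. It follows that $s$ identifies $\cL(A_q)$ with $[pn]_q^{-1}A_q$, equivariantly for $\Gamma$. By flat descent, $H^1(\Sigma,\cH_n\{i\})$ embeds in the $\Gamma$-invariants of the $p$-torsionfree module
\[ \big([pn]_q^{-1}A_q/A_q\big)\{i\}. \]
After inverting $p$, the zeros of $[pn]_q$ are simple, and they are nontrivial $p$-power roots of unity $\zeta$. The displayed module becomes the sum, over the corresponding closed points, of the tangent line at $\zeta$ tensored with $t^i$. An element $\gamma$ close to $1$ fixes $\zeta$ and acts on the cotangent line by $\gamma$. It therefore acts on the whole module by the scalar $\gamma^{i-1}$. Since $i \neq 1$, there are no nonzero invariants.
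\end{proof}

\begin{proposition}[Homotopy invariance]
\label{Homotopy}
Let $B^\bullet$ be a cosimplicial $\delta$-diagram with limit $C$. Let $E$ be a perfect complex on $B^\bullet\langle x \rangle$, with restrictions $E_0$ and $E_1$ to $x=0$ and $x=1$. Then every $\Z_p$-linear map $\theta: H^{2i-1}(C) \to \Z_p$ takes the same value on $r_\lambda(E_0)$ and $r_\lambda(E_1)$.
\end{proposition}

\begin{proof}
Regard $B^\bullet\langle x \rangle$ as a $\delta$-diagram with $\delta(x)=0$. Its limit is $C \ctimes \Z_p\langle x \rangle$. Lift $\theta$ to a map $\theta: C \to \Z_p[1-2i]$, and put $f = (\theta \otimes 1)(r_\lambda(E)) \in \Z_p\langle x \rangle$. Setting $x=0$ or $x=1$ is a map of $\delta$-rings, so the two values in question are $f(0)$ and $f(1)$. We show that $f$ is constant.

For $B' = B^m \ctimes A$, the Chern class map of the prism $B'\langle x \rangle$ factors, naturally in $m$ and $A$, through
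\[ R\Gamma_\Prism((B'/I)\langle x \rangle/B')\{i\} = B^m \ctimes \cH(A)\{i\}. \]
Project to weight $n$ and take limits, using Proposition~\ref{Corep} for the perfect complex $\cH_n\{i\}$. We find that the coefficient of $x^n$ in $\beta_i(E)$ lifts to $H^{2i}(\Sigma, C \ctimes \cH_n\{i\})$. The map $\theta$ sends this group to $H^1(\Sigma,\cH_n\{i\})$, which is zero for $n \geq 1$. Hence the coefficient of $x^n$ in $f$ is zero for $n \geq 1$.
\end{proof}

\begin{corollary}[Rigidity]
\label{Rigid}
Let $k=\overline{k}$ and let $X/k$ be smooth and proper. Let $T = \Spf(\Lambda)$ be a connected smooth formal $W$-scheme, and let $\cE \in \Perf(X^\Prism \times_W T)$. Then the image of $r_\lambda(\cE_z)$ in $H = H^{2i-1}_\crys(X)/\mathrm{torsion}$ is independent of $z \in T(W)$.
\end{corollary}

\begin{proof}
Let $D$ be a $p$-complete and $p$-torsionfree $\delta$-$W$-algebra, and let $g: \Lambda \to D$ be a map of $W$-algebras. With $B^\bullet$ as in Notation~\ref{Crystals}, the $\delta$-diagram $B^\bullet \ctimes_W D$ has limit $R\Gamma_\crys(X) \otimes_W D$. So the regulator of $g^*\cE$ gives an element $f(g) \in H \otimes_W D$, natural for $\delta$-maps in $D$.

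Suppose that $g_0 \equiv g_1$ modulo $p$. Then $g_0 + x(g_1-g_0)$ is a ring map $\Lambda \to D\langle x \rangle/(px(x-1))$. By formal smoothness, it lifts to a map $\Lambda \to D\langle x \rangle$, which specializes to $g_0$ and $g_1$. The module $H \otimes_W D$ is the completion of a free $\Z_p$-module, so its elements are separated by maps to $\Z_p$. Proposition~\ref{Homotopy} therefore gives $f(g_0)=f(g_1)$.

Thus $f(g)$ depends only on the map $\Lambda/p \to D/p$, and every such map lifts to some $g$. In other words, $f$ is a global section of $H \otimes_W \cO_\Prism$ on the prismatic site $(T_k/W)_\Prism$. As $T_k$ is smooth and connected, we have $H^0_\Prism(T_k/W)=W$. So $f \in H$, and we conclude by taking $D=W$.
\end{proof}

\section{Families of crystals}

In this section, $k$ is algebraically closed, and $X/k$ is a connected smooth projective variety of positive dimension with a fixed ample line bundle. A \emph{lattice} is a $p$-torsionfree coherent crystal, and its rank is the generic rank of its value on $X$. By \cite[Theorem 1.1]{Bh} and Riemann--Roch, the value of a lattice of rank $r$ has the Hilbert polynomial of $\cO_X^{\oplus r}$; in particular, it has degree $0$. We prove the following boundedness statement.

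\begin{theorem}[Crystals of given rank are bounded up to isogeny]
\label{Bounded}
Fix $r \geq 1$. There are finitely many connected smooth affine formal $W$-schemes $T_j$ and objects $\cE_j \in \Perf(X^\Prism \times_W T_j)$ such that every lattice of rank $r$ is isogenous to a lattice of the form $(\cE_j)_z$ with $z \in T_j(W)$.
\end{theorem}

We first bound the reductions modulo $p$. The next lemma is the crystalline form of Langton's theorem, due to Esnault--Shiho \cite[Proposition 4.1]{ESConv} for irreducible isocrystals. We recall the argument in the form we need.

\begin{lemma}
\label{Langton}
Every lattice is isogenous to a lattice $E$ such that $E_X$ is torsionfree and slope semistable as a sheaf with connection.
\end{lemma}

\begin{proof}
Locally, a lattice is a finite module with connection on a smooth lift of $X$, so it is projective after inverting $p$. Its double dual $E_0$ is therefore isogenous to it, and $E_0/p$ is torsionfree.

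Suppose that $E_n/p$ is torsionfree but not semistable. Let $U_n$ be its maximal destabilizing subsheaf stable under the connection, let $G_n$ be the quotient, and put $E_{n+1} = \ker(E_n \to G_n)$. There is an exact sequence
\[ 0 \to G_n \xrightarrow{p} E_{n+1}/p \to U_n \to 0. \]
So $E_{n+1}/p$ is torsionfree. If it is not semistable, then $0 < \mu(U_{n+1}) \leq \mu(U_n)$, and equality forces $U_{n+1} \cap G_n = 0$.

Assume that the process never stops. The slopes, and then the ranks, of the $U_n$ are eventually constant. From then on, the maps $p: G_n \to G_{n+1}$ are injections between torsionfree sheaves of the same rank and degree. These sheaves lie in a common double dual, so after reindexing all the maps are isomorphisms. Then $E_0/E_n$ is flat over $W/p^n$, and $\lim_n E_0/E_n$ is a lattice with value $G_0$. This is impossible, as $G_0$ has negative degree.
\end{proof}

\begin{lemma}
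\label{ModP}
There are finitely many pairs $(\Lambda_0,\overline{\cE})$, where $\Lambda_0$ is a smooth $k$-algebra and $\overline{\cE} \in \Perf(X^\HT \times_k \Spec(\Lambda_0))$, with the following properties.
\begin{enumerate}
\item The cohomology groups of the perfect $\Lambda_0$-complex $\RHom(\overline{\cE},\overline{\cE})$ are free.
\item If $E$ is a lattice of rank $r$ as in Lemma~\ref{Langton}, then $E/p$ is the fibre of some $\overline{\cE}$ at a $k$-point.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an embedding $\Omega^1_X \subset \cO_X(m)^{\oplus N}$ with $m \geq 0$. No proper nonzero step $V$ of the Harder--Narasimhan filtration of the $\cO_X$-module $E_X$ is stable under the connection. So the $\cO_X$-linear map $V \to (E_X/V) \otimes \Omega^1_X$ is nonzero, and consecutive slopes differ by at most $\deg \cO_X(m)$. Hence $\mu_{\max}(E_X) \leq (r-1)\deg \cO_X(m)$.

By Langer's theorem \cite[\S 4]{La}, torsionfree sheaves with fixed Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family. Connections on the members of a flat family are parametrized by a scheme of finite type over the base. Cut out the locus where the connection is flat and all $r$-fold products of $p$-curvature operators vanish. These conditions hold for $E_X$, since it is torsionfree of rank $r$ with nilpotent $p$-curvature. This gives a family over a base of finite type satisfying (2). Its endomorphism complex is computed by relative de Rham cohomology, so it is perfect and commutes with base change. Stratifying the base gives smoothness and (1).
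\end{proof}

Next we thicken these families, following Schlessinger's construction of a hull \cite{Sch}.

\begin{lemma}
\label{Hull}
Let $(\Lambda_0,\overline{\cE})$ be as in Lemma~\ref{ModP}. There are a $p$-complete $W$-algebra $R$, topologically of finite type, and $\cE \in \Perf(X^\Prism \times_W \Spf(R))$ with the following property. Every $E \in \Perf(X^\Prism)$ whose reduction is the fibre of $\overline{\cE}$ at a $k$-point is the fibre of $\cE$ at a $W$-point.
\end{lemma}

\begin{proof}
Write $K^j = \mathrm{Ext}^j(\overline{\cE},\overline{\cE})$. We use the deformation theory of perfect complexes, which applies on $X^\Prism$ by \cite[\S 16.2]{SAG} and flat descent. Along a square-zero extension of the base whose kernel is a $\Lambda_0$-module $J$, the obstruction to lifting a deformation of $\overline{\cE}$ lies in $K^2 \otimes_{\Lambda_0} J$. If it vanishes, the isomorphism classes of lifts form a torsor under $K^1 \otimes_{\Lambda_0} J$. Both statements are functorial in the extension.

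\emph{Construction.} Choose a smooth $p$-complete lift $\Lambda$ of $\Lambda_0$ and a basis $e_1,\dots,e_m$ of $K^1$. Put $S = \Lambda[[y_1,\dots,y_m]]$ and $\fm = (p,y_1,\dots,y_m)$. We define ideals $J_n$ and deformations $\cE_n$ over $S/J_n$, starting from $J_1 = \fm$ and $\cE_1 = \overline{\cE}$. Let $o_n \in K^2 \otimes J_n/\fm J_n$ be the obstruction to lifting $\cE_n$ to $S/\fm J_n$. Let $J_{n+1}$ be generated by $\fm J_n$ and the coordinates of $o_n$ in a basis of $K^2$, and let $\cE_{n+1}$ be a lift of $\cE_n$.

Since $\overline{\cE}$ lifts to $\Lambda_0[y]/(y)^2$, we have $J_2 \subset (p)+(y)^2$. We choose $\cE_2$ so that its restriction to $\Lambda_0[y]/(y)^2$ has class $\sum e_j \otimes y_j$.

By functoriality, $o_n$ maps to $o_{n-1}$, so $J_n = J_{n+1} + \fm J_{n-1}$. By induction, $J_n = J_{n+1} + \fm^n$. Map $S$ to $\Lambda\langle x_1,\dots,x_m \rangle$ by $y_j \mapsto px_j$, and put $R_n = \Lambda\langle x \rangle/J_n\Lambda\langle x \rangle$. Then $R_n = R_{n+1}/p^nR_{n+1}$. We take $R = \lim R_n$, with the family $\cE$ defined by the $\cE_n$.

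\emph{Versality.} Suppose that $E/p$ is the fibre of $\overline{\cE}$ at $\Lambda_0 \to k$, and lift this point to $\Lambda \to W$. We construct $\Lambda$-algebra maps $f_n: S \to W$ with
\[ f_n(\fm) \subset pW, \qquad f_n(J_n) \subset p^nW, \qquad f_{n+1} \equiv f_n \bmod p^n, \]
together with compatible isomorphisms $f_n^*\cE_n \simeq E/p^n$. Start with $f_1(y_j)=0$.

Given $f_n$, we have $f_n(\fm J_n) \subset p^{n+1}W$. The image of $o_n$ is the obstruction to lifting $E/p^n$ to $W/p^{n+1}$, which is zero. So $f_n(J_{n+1}) \subset p^{n+1}W$. The two lifts $f_n^*\cE_{n+1}$ and $E/p^{n+1}$ of $E/p^n$ differ by an element $\sum e_j \otimes p^na_j$. Set $f_{n+1}(y_j) = f_n(y_j)+p^na_j$. Modulo $p^{n+1}$, the maps $f_{n+1}$ and $f_n$ agree on $(p)+(y)^2$, and hence on $J_{n+1}$. By the choice of $\cE_2$, replacing $f_n$ by $f_{n+1}$ changes the lift by $\sum e_j \otimes p^na_j$. Thus $f_{n+1}^*\cE_{n+1} \simeq E/p^{n+1}$ as lifts. The limit of the $f_n$ sends each $y_j$ into $pW$, so it gives the required point of $R$.
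\end{proof}

Finally, we make the base smooth.

\begin{lemma}
\label{Smoothen}
Let $R$ be a $p$-complete $W$-algebra, topologically of finite type. There are a smooth quasi-compact formal $W$-scheme $T$ and a map $T \to \Spf(R)$ that is surjective on $W$-points.
\end{lemma}

\begin{proof}
We may assume that $R$ is reduced, $p$-torsionfree and nonzero, and we argue by induction on $\dim R[1/p]$. The ring $R[1/p]$ is excellent of characteristic $0$, so it has a regular blowup with centre in the singular locus \cite{Te}. Extend this to a blowup of $\Spec(R)$ and complete at $p$. We obtain a quasi-compact admissible formal scheme $Z$ with smooth generic fibre. By properness, every $W$-point of $R$ whose generic point lies in the regular locus lifts to $Z$. By formal N\'eron smoothening \cite[Theorem 3.1]{BoS}, there is an admissible blowup of $Z$ whose smooth locus contains all its $W$-points. The remaining $W$-points of $R$ lie in the closure of the singular locus of $R[1/p]$, to which the induction hypothesis applies.
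\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bounded}]
By Lemmas~\ref{Langton}, \ref{ModP} and \ref{Hull}, every lattice of rank $r$ is isogenous to a member of one of finitely many families with bases $\Spf(R)$. Pull these families back to the formal schemes $T$ of Lemma~\ref{Smoothen}, and cover each $T$ by finitely many connected affine opens.
\end{proof}

\section{Vanishing of syntomic Chern classes of crystals}

In this section we prove Theorem~\ref{MainCrys}. We first show that the regulators of a crystal are torsion, and then identify the syntomic Chern class as the boundary of a regulator. We keep Notation~\ref{Crystals}.

\begin{theorem}[Regulators of crystals are torsion]
\label{RegTorsion}
Let $X$ be a smooth proper variety over a perfect field $k$, and let $E \in \Perf(X^\Prism)$. For $i \geq 2$ and $\lambda \in H^{-1}(Q_i)$, the class $r_\lambda(E) \in H^{2i-1}_\crys(X)$ is torsion.
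\end{theorem}

\begin{proof}
Extension of $k$ and pullback along an alteration by a smooth projective variety \cite{dJ} are injective on rational crystalline cohomology. So we may assume that $k = \overline{k}$ and that $X$ is connected, projective and of positive dimension. Put $H = H^{2i-1}_\crys(X)/\mathrm{torsion}$. By Lemma~\ref{Formal}, the regulator induces a homomorphism $\overline{r}: K_0(\Perf(X^\Prism)) \to H$.

\emph{Torsion crystals.} By the $p$-adic filtration and \eqref{Devissage}, the class of a coherent crystal killed by a power of $p$ is an integral combination of classes $[\iota_*\pi^*V]$, with $V$ a vector bundle on $X$. The formation of $\iota_*\pi^*V$ commutes with pullback along maps of smooth varieties. Some twist of $V$ is globally generated, so $V$ is pulled back from the product of a Grassmannian and a projective space. That product has no odd crystalline cohomology. Hence $\overline{r}$ kills torsion crystals. It follows that $\overline{r}$ is invariant under isogeny of lattices, and that it suffices to treat lattices.

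\emph{Finiteness.} Fix a rank, and let $\Xi \subset H$ be the set of values of $\overline{r}$ on lattices of that rank. It is finite by Theorem~\ref{Bounded} and Corollary~\ref{Rigid}. Local Frobenius lifts are flat, so $\varphi^*$ preserves lattices and their rank. Thus $\varphi(\Xi) \subset \Xi$ by Lemma~\ref{Formal}. Since $\varphi$ is injective on $H$, there is an $m \geq 1$ with
\[ \Xi \subset H[1/p]^{\varphi^m=1}. \]

\emph{Weights.} Choose a model $X_0$ of $X$ over a finitely generated subfield $k_0 \subset k$ containing $\mathbf{F}_{p^m}$. By the Dieudonn\'e--Manin classification, $H[1/p]^{\varphi^m=1}$ is unchanged if $k$ is replaced by the algebraic closure of $k_0$. So $\mathrm{Aut}(k/k_0)$ acts on this space through a continuous action of the absolute Galois group of $k_0$. The action preserves $\Xi$, by naturality of the regulator. After enlarging $k_0$, it fixes $\Xi$ pointwise.

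Spread $X_0$ out to a smooth projective family over a connected smooth $\mathbf{F}_{p^m}$-scheme $U$ with function field $k_0$. Its cohomology in degree $2i-1$ is a convergent $F$-isocrystal on $U$ \cite{Og}, with slopes $\geq 0$. Shrink $U$ so that the Newton polygon is constant. The part of slope $0$ is then a sub-$F$-isocrystal, and it corresponds to a $\Q_p$-representation $L$ of $\pi_1(U)$ \cite{Ka,Cr}. We have $H[1/p]^{\varphi^m=1} = L \otimes_{\Q_p} \Q_{p^m}$, and the Galois group of $k_0$ surjects onto $\pi_1(U)$. A nonzero element of $\Xi$ would therefore give a nonzero invariant in $L$. The linear Frobenius of a closed fibre would then have the eigenvalue $1$ on $H^{2i-1}_\crys[1/p]$. All its eigenvalues have weight $2i-1$ by Katz--Messing \cite{KM}, so $\Xi = \{0\}$.
\end{proof}

The next result needs neither properness nor the condition $i \geq 2$.

\begin{proposition}[Syntomic Chern classes via regulators]
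\label{Boundary}
For each $i \geq 1$, there is an element $\lambda_i \in H^{-1}(Q_i)$ such that, for every smooth variety $X$ over a perfect field and every $E \in \Perf(X^\Prism)$, we have
\[ c_i^\Syn(E_X) = \partial\, r_{\lambda_i}(E). \]
\end{proposition}

\begin{proof}
Trivialize the Breuil--Kisin twist of the prism $(\Z_p,(p))$ by the image of $t/(q-1)$, on which $\varphi$ acts by $p^{-1}$. For $C \in \widehat{D}(\Z_p)$, write $p^{-i}C = p^{-i}\Z_p \otimes C$. If $C$ has an endomorphism $\varphi$, set $\Psi_i(C) = \fib(p^{-i}\varphi-1: C \to p^{-i}C)$. For crystalline prisms this agrees with Notation~\ref{ChernPrism}.

\emph{Step 1: removing the Nygaard filtration.} Let $C = R\Gamma_\crys(X)$. There are maps
\[ R\Gamma_\Syn(X,\Z_p(i)) \xrightarrow{f} \Psi_i(C) \xrightarrow{g} R\Gamma_\Syn(X,\Z_p(i)), \]
defined by descent from quasiregular semiperfect rings. For such a ring, the two complexes are
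\[ \big[\mathrm{Fil}^i_{\mathcal N}A_\crys \to A_\crys\big] \subset \big[A_\crys \to p^{-i}A_\crys\big]; \]
the map $f$ is the inclusion and $g$ is multiplication by $p^i$. Thus $gf = p^i$. Moreover, $g$ takes the boundary of $p^{-i}b$ to $\partial b$ for every $b \in H^{2i-1}(C)$.

Taking the limit of the maps in Notation~\ref{ChernPrism} over the prismatic site of $X$ gives a map of sets $\psi: K_0(\Perf(X^\HT)) \to H^{2i}(\Psi_i(C))$. By naturality, $\psi(\pi^*\xi) = f(c_i^\Syn(\xi))$ for $\xi \in K_0(X)$. Using \eqref{Devissage}, choose $\xi$ with $\pi^*\xi = [\iota^*E]$. Then $[E_X] = F_X^*\xi$, and $F_X^*$ acts by $p^i$ on syntomic cohomology of weight $i$. Hence
\begin{equation}
\label{Step1}
c_i^\Syn(E_X) = p^i c_i^\Syn(\xi) = g(\psi(\iota^*E)).
\end{equation}

\emph{Step 2: constructing $\lambda_i$.} For arbitrary $C \in \widehat{D}(\Z_p)$, put
\[ P(C) = R\Gamma(\Sigma, C \ctimes \cO\{i\}), \qquad P'(C) = R\Gamma(\Sigma, C \ctimes \cI^{-i}\{i\}). \]
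The Frobenius on prisms and the inclusion $\cO \subset \cI^{-i}$ give natural transformations $\phi,j: P \to P'$. Evaluation at $(\Z_p,(p))$ gives $e: P(C) \to C$ and $e': P'(C) \to p^{-i}C$. There are homotopies $e'\phi \simeq p^{-i}e$ and $e'j \simeq e$ of maps to $p^{-i}C$, natural in $C$.

By Corollary~\ref{Evaluate} (2), we can choose a natural null-homotopy $h'$ of $e'$. Since $p^{-i}: C \to p^{-i}C$ is an isomorphism, the first homotopy turns $h'$ into a natural null-homotopy $h$ of $e$. The second homotopy, combined with $h$ and $h'$, is a self-homotopy of the zero map $P(C) \to p^{-i}C$. Equivalently, it is a natural transformation $\ell: P(C) \to p^{-i}C[-1]$. By the Yoneda lemma, $\ell(\beta) = p^{-i}\beta(\lambda_i)$ for an element $\lambda_i \in H^{-1}(Q_i)$.

Now suppose that $C$ has an endomorphism $\varphi$, and put $\Theta(C) = \fib(\phi \circ P(\varphi)-j)$. The pair $(e,e')$ induces a map $\Theta(C) \to \Psi_i(C)$. The null-homotopies $h$ and $h'$ are compatible with $\phi \circ P(\varphi)$, by the definition and naturality of $h$, and $\ell$ measures their incompatibility with $j$. So this map is, up to a sign that we absorb into $\lambda_i$, the composite
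\begin{equation}
\label{Step2}
\Theta(C) \to P(C) \xrightarrow{\ell} p^{-i}C[-1] \to \Psi_i(C).
\end{equation}

\emph{Step 3: conclusion.} Take $C = R\Gamma_\crys(X)$ again, and run Construction~\ref{Regulator} with $\Psi_i(B_\alpha \ctimes A)$ in place of $(B_\alpha \ctimes A)\{i\}$. This lifts $\beta_i(E)$ to $H^{2i}(\Theta(C))$. Evaluating the lift at $A=(\Z_p,(p))$ gives $\psi(\iota^*E)$. By \eqref{Step2}, the class $\psi(\iota^*E)$ is therefore the boundary of $p^{-i}r_{\lambda_i}(E)$. The proposition follows from \eqref{Step1}.
\end{proof}

Fix such elements $\lambda_i$, and set $\widehat{c}_i(E) = r_{\lambda_i}(E)$. Theorem~\ref{RegTorsion} and Proposition~\ref{Boundary} together give our main result in characteristic $p$.

\begin{theorem}[Syntomic Chern classes of crystals]
\label{SynVanish}
Let $X$ be a smooth proper variety over a perfect field, let $E \in \Perf(X^\Prism)$, and let $i \geq 2$. Then $\widehat{c}_i(E)$ is torsion and $c_i^\Syn(E_X) = \partial \widehat{c}_i(E)$. In particular, $c_i^\Syn(E_X)$ is killed by the exponent of the torsion subgroup of $H^{2i-1}_\crys(X)$, and it vanishes if $H^{2i-1}_\crys(X)$ is torsionfree. \qed
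\end{theorem}

\section{The annihilator of Chern classes of prismatic crystals}

In this section, fix a bounded prism $(A,I)$ and an integer $i>0$. We prove Theorem~\ref{MainPrism}; only \S\S 2 and 3 are used.

\subsection{Integral vanishing}

We work in the generality of \cite[Theorem 7.7]{Bh}.

\begin{theorem}[Chern classes of prismatic crystals]
\label{PrismVanish}
Let $X$ be a presheaf on $p$-nilpotent $A/I$-algebras, and let $M$ be a Hodge--Tate crystal of perfect complexes on $(X/A)_\Prism$ that lifts to a prismatic crystal of perfect complexes. Then
\[ \fa_i(A) \cdot c_i(M) = 0 \quad \text{in} \quad H^{2i}_\Prism(X/A)\{i\}. \]
The same holds for any $M \in \Perf(X)$ that lifts to a $\varphi$-twisted prismatic crystal.
\end{theorem}

\begin{proof}
If $M \in \Perf(X)$ lifts to a $\varphi$-twisted crystal, then its associated Hodge--Tate crystal lifts to a prismatic crystal \cite[Construction 7.17]{Bh}. So it is enough to prove the first statement. The class $c_i(M)$ is obtained by applying the natural map
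\[ K(B) \to K(B/IB) \to \Omega^\infty(B\{i\}[2i]) \]
to the lift, and taking the limit over $B \in (X/A)_\Prism$. It suffices to show that $\fa_i(A)$ kills the homotopy class of this map, viewed as a map of functors on bounded prisms over $A$. By \cite[Corollary 4.9]{Bh}, we may restrict it to $\Z \times B\GL_\infty(B)$. There it does not depend on the factor $\Z$.

Let $B_r^n$ be the $p$-completed free $\delta$-ring on the coordinate ring of $(\GL_r)^n$. It is $p$-torsionfree, and the prism $B_r^n \ctimes A$ corepresents $B \mapsto \GL_r(B)^n$ \cite[Example 7.11]{Bh}. So our map is an element of
\[ H^{2i}\big(\lim_{r,n} B_r^n \ctimes A\{i\}\big). \]
The rings $B_r^n$ form a $\delta$-diagram; let $C$ be its limit. The map $B\GL_\infty \to K$ gives a point $\xi$ of $\lim_{r,n} K(B_r^n)$. By Construction~\ref{Regulator}, our element is the image of $\beta_i(\xi)$ under
\[ H^{2i}(\Sigma, C \ctimes \cO\{i\}) \to H^{2i}(C \ctimes A\{i\}) \to H^{2i}\big(\lim_{r,n} B_r^n \ctimes A\{i\}\big). \]
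The image of the first map is killed by $\fa_i(A)$, by Corollary~\ref{Evaluate} (1), and the second map is $A$-linear.
\end{proof}

\subsection{Optimality}

The bound is attained by finite groups acting freely on spheres. For the corresponding bounds on Chern classes of group representations, see Eckmann--Mislin \cite{EM}.

\begin{theorem}[The bound is attained]
\label{Optimal}
There are a smooth projective formal $A/I$-scheme $X$ and a vector bundle $M$ on $X$, lifting both to a prismatic crystal and to a $\varphi$-twisted prismatic crystal, such that the annihilator of $c_i(M) \in H^{2i}_\Prism(X/A)\{i\}$ is $\fa_i(A)$.
\end{theorem}

\begin{proof}
Write $w=w_i$. If $w=1$, the trivial bundle will do, so assume $w>1$. Let $W_0$ be the ring of integers in a sufficiently large finite unramified extension of $\Q_p$, and put $A_0 = W_0 \otimes_{\Z_p} A$.

\emph{A representation.} We choose a group $G$ of order $w$ and a $W_0[G]$-lattice $V$ of rank $i$ such that $G$ acts freely on $V \smallsetminus \{0\}$.
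\begin{itemize}
\item If $p$ is odd, or if $p=2$ and $i$ is odd, take $G = \Z/w$. The rank of $\Z_p[\zeta_w]$ divides $i$, and we let $V$ be a sum of copies of $W_0 \otimes \Z_p[\zeta_w]$.
\item If $p=2$ and $a = v_2(i) \geq 1$, take the generalized quaternion group of order $2^{a+2}$. Its faithful $2$-dimensional representations have character field $\Q_2(\zeta+\zeta^{-1})$, where $\zeta$ has order $2^{a+1}$. This field is totally ramified of degree $2^{a-1}$. Its unramified quadratic extension splits every quaternion algebra, so the representations are defined over that extension. Restriction of scalars gives a $W_0[G]$-lattice of rank $2^a$, and we let $V$ be a sum of copies of it.
\end{itemize}
After extending scalars to $\mathbf{C}$, the group $G$ acts freely on the sphere $S^{2i-1}$ of $V$. By the Gysin sequence, the top Chern class of $V$ generates $H^{2i}(G,\Z) \simeq \Z/w$, and $H^{2i+1}(G,\Z)=0$.

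\emph{The classifying stack.} The stack $BG \times \Spf(A_0/I)$ has prismatic cohomology $R\Gamma(G,A_0)$ relative to $A$. The cosimplicial $\delta$-diagram $\mathrm{Map}(G^\bullet,W_0)$ has limit $C = R\Gamma(G,W_0)$, and $V$ is a vector bundle on it. The class $c_i(V)$ on the stack is the value of $\beta_i(V)$ at $A$.

Choose a projection $C[2i] \to H^{2i}(C) = W_0/w$. It induces $H^{2i}(G,A_0\{i\}) \simeq A_0\{i\}/w$. By Proposition~\ref{Corep}, the composite $Q_i \to C[2i] \to W_0/w$ equals $\kappa\tau_i$ for some $\kappa \in W_0/w$, which does not depend on $A$. Thus
\[ c_i(V) = \kappa\, \tau_i(A) \in A_0\{i\}/w. \]
To see that $\kappa$ is a unit, take for a moment the prism $A_{\mathrm{inf}}$ of $\cO_{\mathbf{C}_p}$, and an embedding $W_0 \to \cO_{\mathbf{C}_p}$. On the corresponding component, the Chern class is the image of the \'etale Chern class in $H^{2i}(G,\Z_pt^i)$ \cite[Remark 9.2.5]{APC}. The latter is a generator, so its image is nonzero modulo $p$. Hence $\kappa$ is a unit. As $A_0$ is free over $A$, the annihilator of $c_i(V)$ is $\fa_i(A)$ for every $A$.

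\emph{A projective approximation.} By the Godeaux--Serre construction \cite{Se}, there are a projective space $\mathbf{P}$ over $W_0$ with a linear $G$-action and a smooth complete intersection $Y \subset \mathbf{P}$ of relative dimension $2i+1$ on which $G$ acts freely. Base change both along $\Z_p \to A/I$, and put $X = Y/G$.

The cone of $R\Gamma_\Prism(\mathbf{P}/A) \to R\Gamma_\Prism(Y/A)$ is a perfect complex of Tor amplitude $\geq 2i+1$. Indeed, this can be checked at maximal ideals, where it follows from the Hodge--Tate comparison and the weak Lefschetz theorem for the Hodge cohomology of complete intersections \cite{De}. Taking $G$-cohomology gives $H^{2i}_\Prism([\mathbf{P}/G]/A) \simeq H^{2i}_\Prism(X/A)$. By the projective bundle formula, $H^{2i}(G,A_0)$ injects into this group. So the bundle $M$ on $X$ attached to $V$ has a Chern class with annihilator $\fa_i(A)$. Finally, $M$ comes from a local system of $W_0$-modules with finite monodromy. Tensoring this local system with the structure sheaf of the prismatization, or of its Frobenius twist, gives the two lifts.
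\end{proof}

We end with the example announced in the introduction. In \cite[Question 7.16]{Bh}, it is asked whether $w_i$ kills $c_i^\Syn(M)$ when $X/\Z_p$ is proper and regular and $M$ underlies a prismatic $F$-gauge.

\begin{example}[An $F$-gauge with a Chern class of infinite order]
\label{Tate}
Let $X/\Z_p$ be the $p$-adic completion of the minimal regular model of the Tate curve $X_\eta = \mathbf{G}_m/p^{\Z}$. The uniformization extends to an \'etale $\Z$-covering of $X$. Choose $u \in 1+p^2\Z_p$ with $u \neq 1$. The character $n \mapsto u^n$ defines a $\Z_p$-local system $L$ of rank $1$ on $X$. The line bundle $M = L \otimes \cO_X$ underlies the $F$-crystal $L \otimes \cO_\Prism$ and the $F$-gauge $L \otimes \cO_{X^\Syn}$.

On $X_\eta$, the bundle $M$ has the constant factor of automorphy $u$. It therefore corresponds to $u^{\pm 1}$ in $\mathrm{Pic}^0(X_\eta) = \Q_p^*/p^{\Z} = \Z_p^*$. Suppose that $m\,c_1^\Syn(M)=0$. By the Kummer sequence, $M^{\otimes m}$ is then divisible by every power of $p$ in $\mathrm{Pic}(X_\eta) = \Z \times \Z_p^*$. This forces $u^m=1$, so $m=0$. Thus $c_1^\Syn(M)$ has infinite order. The example uses the bad reduction of $X$, and it leaves the question open for smooth $X$.
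\end{example}

\end{document}
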